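\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,geometry,hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{cor}{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\def\RR{{\mathbb R}}\def\ZZ{{\mathbb Z}}\def\QQ{{\mathbb Q}}
\def\Ad{{\mathbb A}}\def\EE{{\mathbb E}}\def\BB{{\mathbb B}}
\def\hZ{\widehat{\mathbb Z}}
\def\scrB{{\mathcal B}}\def\scrC{{\mathcal C}}\def\scrD{{\mathcal D}}
\def\scrG{{\mathcal G}}\def\scrH{{\mathcal H}}\def\scrI{{\mathcal I}}
\def\scrK{{\mathcal K}}\def\scrL{{\mathcal L}}\def\scrN{{\mathcal N}}
\def\scrR{{\mathcal R}}\def\scrT{{\mathcal T}}\def\scrX{{\mathcal X}}
\def\scrY{{\mathcal Y}}\def\scrZ{{\mathcal Z}}
\def\SL{\operatorname{SL}}\def\GL{\operatorname{GL}}
\def\ASL{\operatorname{ASL}}\def\SO{\operatorname{SO}}
\def\S{\mathrm S^{n-1}}
\def\ve{\varepsilon}

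\title[Affine lattices in thin shells]{Poisson statistics for affine lattices in thin shells and the Berry--Tabor conjecture for flat tori with flux}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that, in every fixed dimension $n\geq5$, the points of a random affine lattice in a spherical shell of bounded volume converge to a Poisson process as the radius tends to infinity. This gives a Gumbel law for the translation action on the space of affine lattices, with the supremum taken over spheres. It also proves the Berry--Tabor conjecture, in probability, for flat tori with Aharonov--Bohm flux: consecutive level spacings are asymptotically independent and exponentially distributed. The proof uses no correlations of high order. It rests on the rigidity of self-joinings of a limiting adelic point process.
\end{abstract}

\maketitle
\tableofcontents

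\section{Introduction}\label{secIntro}

Let $n\geq5$, $G=\ASL(n,\RR)$, $\Gamma=\ASL(n,\ZZ)$, and let $\mu$ be the $G$-invariant probability measure on $\scrX=\Gamma\backslash G$. We identify $\Gamma g$ with the affine lattice $\scrL=\ZZ^ng$. Put $E(v)=\omega_n|v|^n$, where $|\cdot|$ is the Euclidean norm and $\omega_n$ is the volume of the unit ball. The lattice points near the sphere $E(v)=T$ are described by the measure
\begin{equation}
\Xi_T(\scrL)=\sum_{v\in\scrL\setminus\{0\}}\delta_{(v/|v|,\;E(v)-T)}
\end{equation}
on $\S\times\RR$. We write $d\xi$ for the uniform probability measure on $\S$.

\begin{thm}\label{mainthm}
Let $\scrL$ be distributed according to a probability measure $\lambda$ that is absolutely continuous with respect to $\mu$. As $T\to\infty$, $\Xi_T(\scrL)$ converges in distribution to a Poisson process of intensity $d\xi\,dt$. If $T_1,\ldots,T_j\to\infty$ with bounded ratios, and $|T_i-T_{i'}|\to\infty$ for $i\neq i'$, then $\Xi_{T_1},\ldots,\Xi_{T_j}$ converge jointly to independent Poisson processes.
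\end{thm}

Marklof, Str\"ombergsson and Yu \cite{MSY} found the extreme value laws of certain unipotent actions on the space of lattices. In their setting the region that the lattice must avoid can be renormalised to a fixed set, and the limit laws are not of Gumbel type. They ask about more general actions. For these the region is typically a thin neighbourhood of a curved variety, and no such renormalisation exists. Theorem \ref{mainthm} settles the model case of the sphere, and shows that curvature produces the Gumbel law. Let $h_s(\scrL)=\scrL-s$ be the unipotent action of $\RR^n$ on $\scrX$, and let $\alpha(\scrL)=\max_{v\in\scrL}|v|^{-1}$.

\begin{cor}\label{corGumbel}
For $\lambda$ as above and $Y\in\RR$,
\begin{equation}
\lim_{R\to\infty}\lambda\Big\{\scrL:\sup_{|s|=R}\log\alpha(h_s(\scrL))>Y+(n-1)\log R\Big\}=1-\exp(-2n\omega_ne^{-Y}).
\end{equation}
\end{cor}

The main application is to spectral statistics. Write $\scrL=\scrL_0+\beta$ with $\scrL_0$ a lattice. The numbers $4\pi^2|v|^2$, $v\in\scrL$, are the eigenvalues of the Laplacian on the flat torus $\RR^n/\scrL_0^*$ with flux $\beta$, that is, with boundary conditions $\varphi(x+m)=e^{2\pi i\beta\cdot m}\varphi(x)$. The values $E(v)$, listed as $E_1\leq E_2\leq\cdots$, form the spectrum unfolded to mean spacing one. Berry and Tabor \cite{BT} conjectured that for generic integrable systems such a sequence has the local statistics of a Poisson process.

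\begin{thm}\label{thmBT}
For every $j\geq1$ and every bounded continuous $h:\RR^j\to\RR$,
\begin{equation}
\frac1N\sum_{i\leq N}h(E_{i+1}-E_i,\ldots,E_{i+j}-E_{i+j-1})\longrightarrow\int_{\RR_{\geq0}^j}h(s)\,e^{-s_1-\cdots-s_j}\,ds
\end{equation}
in probability with respect to $\mu$, as $N\to\infty$.
\end{thm}

\begin{remark}
The convergence therefore holds for almost every torus and flux along a deterministic subsequence. We do not obtain almost sure convergence along the full sequence, or a rate. The proof needs both the random flux and $n\geq5$. In particular, the extreme value law for general unipotent actions on $\SL(n,\ZZ)\backslash\SL(n,\RR)$ remains open.
\end{remark}

Earlier results for flat tori concern correlations of bounded order. Poisson pair correlation is due to Sarnak \cite{Sarnak} for almost all two-dimensional tori, and to Eskin, Margulis and Mozes \cite{EMM}, Marklof \cite{Marklof}, Margulis and Mohammadi \cite{MM}, and Kim, Marklof and Welsh \cite{KMW} under Diophantine conditions. See \cite{ABR} for averaged triple correlations. The closest result is that of VanderKam \cite{VanderKam}, who established the $k$-point correlations of almost all tori of dimension at least $2k$. Finitely many correlations do not determine the spacing distribution, and to our knowledge it had not been found for a generic flat torus of any dimension. Likewise, the first two moments are known for randomly shifted thin annuli \cite{CLM}. Full Poisson laws were known when there is an unbounded supply of independence: for curves drawn from an infinite-dimensional family \cite{Sinai,Major}, for growing dimension \cite{Sodergren,Klartag}, and for regions spread over many scales \cite{BG}.

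We argue by contradiction. In Sections \ref{secAdelic} and \ref{secLimit} we pass to a limit process that is invariant under Hecke operators and under the shears $t\mapsto t+f(\xi)$, with $f$ a spherical harmonic of degree one or two. If this process is not Poisson, then each of its points can be recognised from the others (Sections \ref{secJoin} and \ref{secPredict}). It follows that two invariantly coupled copies which nearly agree differ by an exact symmetry (Section \ref{secRigid}). Two independent copies nearly agree on a large window with positive probability. In Section \ref{secProp} we show that they must then agree at all scales, up to a Lie group whose dimension is too small for this to be possible. The theorems are deduced in Section \ref{secX}.

Several ideas are borrowed. The shears turn the limit into a stationary hyperplane process, and Lemma \ref{lemPairs} is a version of Krickeberg's theorem \cite{Krickeberg} on such processes. Kallenberg's example \cite{Kallenberg}, built from a random lattice, shows that stationarity alone does not force Poisson statistics. Recognising points from their Palm measures goes back to Mecke's characterisation of the Poisson process \cite{Mecke}. Following the drift of nearby configurations in order to produce joinings is Ratner's method \cite{Ratner}. A related rigidity theorem for invariant random subsets of $\ZZ^n$, proved by different means, is in \cite{FM}.

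\section{Adelic lattices}\label{secAdelic}

Let $\Lambda=\QQ^ng\subset\Ad^n$, with $g$ distributed according to the invariant probability measure on $\ASL(n,\QQ)\backslash\ASL(n,\Ad)$. The law of $\Lambda$ is invariant under $\ASL(n,\Ad)$ and under $\GL(n,\QQ)$. We write points as $z=(v,\ell)\in\RR^n\times\Ad_f^n$ and call $\ell$ the \emph{label}. The points with label in $\hZ^n$ project to a $\mu$-distributed affine lattice. We give $\hZ$ measure one. Throughout, $K$ denotes a compact open subgroup of $\ASL(n,\hZ)$.

\subsection{Mean values}
By the formulas of Siegel and Rogers \cite{Siegel,Rogers}, for $j\leq n$,
\begin{equation}\label{Siegel}
\EE\sum_{\substack{z_1,\ldots,z_j\in\Lambda\\ \text{affinely independent}}}f(z_1,\ldots,z_j)=\int f .
\end{equation}
Let $W$ be the product of a Borel set in $\RR^n$ and a coset of a compact open subgroup of $\Ad_f^n$, and let $M$ be its volume. Then
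\begin{equation}\label{dependent}
\EE\,\#\{\text{affinely dependent quadruples in }\Lambda\cap W\}\ll M+M^3 .
\end{equation}
Indeed, we may take the coset to be $\hZ^n$ and fix the first point. Triples of differences of rank one and two contribute at most $M\sum|a|^{-n}$ and $M^2\sum|a|^{-n}$, up to a constant, with $a$ running over primitive vectors in $\ZZ^3$.

We write $\EE_z$ and $\EE_{z,z'}$ for expectation conditioned on $z\in\Lambda$, respectively $z,z'\in\Lambda$. These are integrals over adelic homogeneous spaces of $\SL_n$ and $\ASL_{n-1}$. Rogers' formula also gives $\EE_z\#(\Lambda\cap W)^2\ll1+M^2$.

The map $w\mapsto\widehat w=\sum_{z\in\Lambda}w(z)-\int w$ extends, by \eqref{Siegel}, to an isometry defined on $L^2(\Ad^n)$. For a bounded function $F$ of $\Lambda$, put
\begin{equation}\label{wF}
w_F(z)=\EE_zF-\EE F .
\end{equation}
Then $\widehat{w_F}$ is the orthogonal projection of $F$ onto the range of this isometry, so $\|w_F\|_2\leq\|F\|_2$.

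Write $\Lambda=\Lambda_0+\beta$ with $\Lambda_0$ linear, and expand $F=\sum_{\theta\in\Lambda_0^*}F_\theta(\Lambda_0)e(\theta\cdot\beta)$. For $\theta\neq0$, the function $F_\theta$ lives on the space of those $\Lambda_0$ with $\theta\in\Lambda_0^*$, which is again a homogeneous space of $\ASL_{n-1}$. We have $\|F-F_0\|_2^2=\int\|F_\theta\|_2^2\,d\theta$. The mean of $F_\theta$ is $\widetilde w_F(\theta)$, where the tilde denotes the Fourier transform.

\subsection{Mixing}
By strong approximation, $\SL(d,\QQ_2)$ and $\ASL(d,\QQ_2)$ act ergodically on the corresponding adelic homogeneous spaces.

\begin{lem}\label{lemMix}
Let $H$ be one of these two groups, with $d\geq3$, and fix a compact open subgroup of $H$. Consider unit vectors fixed by this subgroup, in unitary representations of $H$ without invariant vectors. Their matrix coefficients tend to zero, uniformly in the vectors and the representation, as the linear part of $h\in H$ tends to infinity.
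\end{lem}

\begin{proof}
For $\SL(d,\QQ_2)$ this is contained in \cite[Theorem 1.1]{Oh}. That case also covers translation-invariant vectors for $\ASL(d,\QQ_2)$. On their orthogonal complement, the spectral measures of our vectors with respect to the translations are invariant under an open subgroup of $\SL(d,\QQ_2)$. They therefore have densities $f_1^2,f_2^2$ on $\QQ_2^d$. The coefficient is bounded by a coefficient of $f_1,f_2$ in $L^2(\QQ_2^d)$, to which the first case applies.
\end{proof}

\subsection{A fourth moment inequality}
Let $w\in L^2\cap L^\infty$ be real, with bounded Fourier transform. Group the terms of $\widehat w=\sum_{\theta\neq0}\widetilde w(\theta)e(\theta\cdot\beta)$ according to the line $\mathfrak l=\QQ\theta$. This gives $\widehat w=\sum_{\mathfrak l}\Phi_{\mathfrak l}$, and we define a norm by $[w]^4=\EE\sum_{\mathfrak l}\Phi_{\mathfrak l}^4$. It is controlled in two cases.
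\begin{itemize}
\item If $F$ is bounded and $F_0=0$, then for $w=w_F$ the function $\Phi_{\mathfrak l}$ is a conditional mean of $F$. Hence $[w_F]\leq\|F\|_\infty$.
\item We have $[w]^4=\sum_a\int\prod_{i\leq4}\widetilde w(a_i\theta)\,d\theta$, summed over $a\in\mathbb P^3(\QQ)$ with $\sum a_i=0$ and all $a_i\neq0$. Each term is the expected sum of $\prod w(z_i)$ over quadruples whose only affine relation is $\sum a_iz_i=0$. So $[w]^4\ll M+M^3$ if $|w|\leq1_W$, by \eqref{dependent}.
\end{itemize}

\begin{lem}\label{lemFour}
If $w$ is also $K$-invariant, then
$\|\widehat w\|_4^4\leq4\|w\|_4^4+4[w]^4+O_K(\|w\|_2^4)$.
\end{lem}

\begin{proof}
After convolving with a Fej\'er kernel we may assume that $\widetilde w$ has compact support. Then $\EE\,\widehat w^4$ is the expected sum of $\prod\widetilde w(\theta_i)$ over nonzero $\theta_1,\ldots,\theta_4\in\Lambda_0^*$ with sum zero. We evaluate it by Siegel's formula.

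Quadruples of rank three give $\int w^4$, and those of rank one give $[w]^4$. Quadruples on exactly two lines give $3\|w\|_2^4$. Those on exactly three lines give $6\int w^2w_1$, where $\widetilde w_1(\theta)$ is the Fourier coefficient of $\Phi_{\QQ\theta}^2$ at $\theta\neq0$. Here $\|w_1\|_2\leq[w]^2$.

It remains to consider four distinct coplanar lines. Let $\Phi^*_{\mathfrak l}$ be the maximum of $|\Phi_{\mathfrak l}|$ over the finitely many $\ASL(n,\hZ)$-translates of $\Lambda$. It is a function on $\RR^n\times\RR/\ZZ$, of $L^2$ norm $O_K(\|w\|_2)$, evaluated at $(\theta,\theta\cdot\beta)$, where $\theta$ is the primitive vector of the real dual lattice on $\mathfrak l$. Four coplanar vectors can be written as $a_i\vartheta_1+b_i\vartheta_2$, where $\vartheta_1,\vartheta_2$ are independent dual vectors and $(a_i),(b_i)$ is a chosen basis of a primitive sublattice of $\ZZ^4$ of rank two. Put $d_{ij}=a_ib_j-a_jb_i\neq0$. By Siegel's formula and Cauchy--Schwarz, each sublattice contributes $O_K(D^{-n/2}\|w\|_2^4)$, where
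\[
D=\max(|d_{12}d_{34}|,|d_{13}d_{24}|,|d_{14}d_{23}|).
\]
The three products satisfy the Pl\"ucker relation, so $O(X^{2+\ve})$ sublattices have $D\leq X$. The sum converges because $n\geq5$.
\end{proof}

Split labels as $\ell=(x,y)\in\Ad_f^{n-2}\times\Ad_f^2$, and let $U$ be the abelian group of maps
\begin{equation}
u(B,c):(x,y)\mapsto(x,\,y+xB+c),\qquad B\in\Ad_f^{(n-2)\times2},\quad c\in\Ad_f^2 .
\end{equation}
Let $\mathsf E_m$ denote the average over $u(0,c)$ with $c\in2^{-m}\ZZ_2^2$. Let $\scrR_r$ denote the average over $u(B,0)$ with entries of $B$ in $2^{-r}\ZZ_2$, and put $q=2^{-r(n-2)}$.

\begin{lem}\label{lemSparse}
Fix $K$ and $m$. Let $F$ be bounded, let $w$ be as in Lemma \ref{lemFour}, and assume that both are $K$-invariant and annihilated by $\mathsf E_m$. Then, uniformly in $F$ and $w$, as $r\to\infty$,
\begin{equation}
\|\scrR_r(F-\widehat{w_F})\|_2=o(q^{1/2})\|F\|_2,\qquad
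\|\scrR_r\widehat w\|_4^4\ll q\|w\|_4^4+q^2\|w\|_2^4+q^3[w]^4 .
\end{equation}
\end{lem}

\begin{proof}
Write the $2$-adic component of $\theta$ as $(\theta',\theta'')$, dual to $(x,y)$. The hypotheses confine it to a compact set on which $\theta''\neq0$. The square of the first norm is the average over $B$ of the correlation of $F-\widehat{w_F}$ with its translate by $u(B,0)$. This translate shifts $\theta'$ by $\pm\theta''\,{}^{\mathrm t}\!B$. Thus a given $\theta$ contributes only if $\theta''\,{}^{\mathrm t}\!B$ is bounded, which has probability $O(q)$. In that event $u(B,0)$ is a bounded element times an element of the stabiliser of $\theta$, whose linear part is large when $B$ is. Since $B$ has two columns, it is large with conditional probability tending to one. The Fourier coefficients of $F-\widehat{w_F}$ have mean zero, so Lemma \ref{lemMix} and Cauchy--Schwarz give the first bound.

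After Fourier transformation in $y$, the operator $\scrR_r$ multiplies $w$ by the indicator function of $|x|_2|\theta''|_2\leq2^{-r}$. As $w$ is locally constant, there is $r_0=r_0(K,m)$ such that, for $r\geq r_0$, $\scrR_rw$ is obtained from $\scrR_{r_0}w$ by multiplying the $2$-adic component of $x$ by $2^{r_0-r}$. This scales $\|\cdot\|_4^4$, $\|\cdot\|_2^4$ and $[\,\cdot\,]^4$ by constant multiples of $q$, $q^2$ and $q^3$. It does not change the constant in Lemma \ref{lemFour}, by $\GL(n,\QQ)$-invariance. Finally, $\scrR_{r_0}$ contracts all three norms.
\end{proof}

\section{The limit process}\label{secLimit}

Fix a sequence $T\to\infty$. All limits in $T$ are taken along a fixed non-principal ultrafilter. A \emph{shell} $\sigma$ is a sequence $T_\sigma$ with $\lim T_\sigma/T=\rho_\sigma^n\in(0,\infty)$. We identify shells whose difference has a finite limit, and fix a representative of each. For a countable set $\mathfrak S$ of shells, let
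\[
\scrY=\mathfrak S\times\S\times\RR\times\Ad_f^n ,
\]
with its product measure $dz$. A point $(v,\ell)\in\Lambda$ is recorded on the shell $\sigma$ as $(\sigma,\xi,t,\ell)$, with $\xi=v/|v|$ and $t=E(v)-T_\sigma$. The resulting point processes converge in distribution to a process $\Omega$ on $\scrY$. By \eqref{Siegel} and \eqref{dependent}, $\Omega$ has intensity $dz$, pair correlation measure $dz\,dz'$ and locally finite fourth moments. In particular, distinct points almost surely have distinct directions $\xi$.

Let $\scrH_l$ be the space of spherical harmonics of degree $l$, and let $P=\scrH_1\oplus\scrH_2$. The affine maps $v\mapsto v\exp(X/T)+T^{1/n-1}v_0$, with $X$ traceless, preserve the law of $\Lambda$. In the limit they act as the \emph{shears}
\begin{equation}\label{shear}
t\mapsto t+\rho_\sigma^{n-1}f_1(\xi)+\rho_\sigma^nf_2(\xi),\qquad(f_1,f_2)\in P .
\end{equation}
Hence $\Omega$ is invariant under the abelian group $A=P\times U$. It is also invariant under $\scrC=\SO(n)\times\hZ^{n-2}$, which rotates $\xi$ and translates $x$. It is ergodic under $U$, because Lemma \ref{lemMix} is uniform in $T$.

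Two points of $\scrY$ are \emph{parallel} if they have the same $(\rho_\sigma,\xi,x)$. The linear forms on $P$ that \eqref{shear} attaches to different pairs $(\rho,\xi)$ are linearly independent.

A \emph{test function} is a compactly supported function $\phi:\scrY\to[0,\frac12)$ that is smooth in $(\xi,t)$ and locally constant in $\ell$. Put $F_\phi=\prod_{z\in\Omega}(1-\phi(z))$. We use the same symbol for the corresponding function of $\Lambda$ at finite $T$.

A rotation by $\ve$, or a translation by $\ve T^{1/n-1}$, changes $F_\phi$ by $O(\ve)$ times the number of points in a set of bounded volume. So $w_{F_\phi}$ is uniformly Lipschitz in $\xi$, and Lipschitz in $E(v)$ with constant $O((T/E(v))^{1-1/n})$. It is also $K$-invariant for some $K$, and has $L^2$ norm at most one. It therefore converges locally uniformly on every shell, to a limit that is nonzero on only countably many shells. Using a countable dense family of test functions and iterating, we enlarge $\mathfrak S$ so that these limits vanish on all shells outside $\mathfrak S$.

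Let $F_\phi^!$ be the product $F_\phi$ with the factor of the distinguished point omitted, and set
\begin{equation}\label{Wdef}
W_\phi(z)=\EE_zF^!_\phi-\EE F_\phi=\frac{w_{F_\phi}(z)+\phi(z)\EE F_\phi}{1-\phi(z)} .
\end{equation}
This function is continuous. It has two bounded derivatives in $t$, as one sees by applying shears to $\phi$. On the union of the shells with a given $\rho$, it tends to zero at infinity. Moreover
\begin{equation}\label{Wprop}
\|W_\phi\|_2\leq2+2\|\phi\|_2,\qquad
\frac{d}{ds}\EE F_{\phi+s\psi}\Big|_{s=0}=-\int\psi\,(W_\phi+\EE F_\phi)\,dz .
\end{equation}

\section{Joinings}\label{secJoin}

Throughout this section, $(\Omega,\Omega')$ is an ergodic $A$-invariant coupling of two copies of the limit process. A \emph{mark} is a bounded $A$-invariant function $a_z$ of the pair of configurations and of a point $z$ in one of them. The measure $\sum a_z\delta_z$ has intensity $\bar a(z)\,dz$, where $\bar a$ depends only on $(\sigma,\xi,x)$. We write $\langle\,\cdot\,\rangle_z$ for conditional expectation, under the Campbell measure, given the position of $z$ and all its marks. Let $z^*$ be the point of $\Omega$ parallel to $z$, if there is one. Bounded functions of its shell and of its displacement from $z$ are marks. Any function evaluated at a non-existent $z^*$ is taken to be zero.

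\begin{lem}\label{lemPairs}
Let $z$ and $z'$ each run over one of $\Omega,\Omega'$, with marks $a,a'$. Then
\begin{equation}
\EE\sum_{z,z'\text{ not parallel}}a_za'_{z'}\psi(z,z')=\iint\bar a(z)\bar a'(z')\psi(z,z')\,dz\,dz' .
\end{equation}
\end{lem}

\begin{proof}
Each $z$ has at most one $z'$ with the same $(\rho,\xi)$. For such pairs $x=x'$. Otherwise $y-y'$ would have a finite distribution invariant under the translations $(x-x')B$.

On the remaining pairs, $P$ translates $t$ and $t'$ independently, so the pair measure is invariant under $P\times P$. By the mean ergodic theorem it equals $\EE(m\otimes m')$, where $m,m'$ are the $P$-averages of the two marked measures. These are dominated by multiples of $dz$, since the unmarked averages are deterministic. Hence the pair measure is absolutely continuous. For almost all $(x,x')$ the group $U$ translates $y$ and $y'$ independently. The pair measure is thus invariant under $A\times A$, and the claim follows by averaging and ergodicity.
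\end{proof}

The next lemma says that $\Omega$ is correlated with a point of $\Omega'$ only if it contains a parallel point. This step uses the arithmetic origin of $\Omega$.

\begin{lem}\label{lemOne}
For $F=F_\phi(\Omega)$ and $z$ in $\Omega$ or $\Omega'$, we have $\langle F\rangle_z=\EE F+w_F(z^*)$.
\end{lem}

\begin{proof}
We must show, for all marks $a$ and all smooth compactly supported $\psi$, that
\begin{equation}\label{oneid}
\EE\sum_za_z\psi(z)(F-\EE F)=\EE\sum_za_z\psi(z)w_F(z^*).
\end{equation}
Both sides are $O(\|\psi\|_2)$. For the left side this follows from Lemma \ref{lemPairs}, and for the right side from the injectivity of $z\mapsto z^*$. For a nonzero shear $f\in\scrH_2$, the functions $(1-\mathsf E_m)(\psi\circ f^{-1}-\psi)$ span a dense subspace of $L^2(\scrY)$. So it suffices to prove \eqref{oneid} with $F$ replaced by $F'=(1-\mathsf E_m)(F\circ f-F)$. At finite $T$, $f$ stands for a linear map $\exp(X/T)$.

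This map moves $v$ by $O(|v|/T)$, so $|w_{F'}|\ll(E(v)/T)^{1/n}$. Fix $\delta>0$. The Lipschitz bounds, the $K$-invariance and the $L^2$ bound now confine the set $\{|w_{F'}|\geq\delta\}$ to boundedly many unit intervals of $E(v)$, all with $E(v)\asymp T$, and to a compact set of labels. Hence there is a compactly supported cut-off $\chi$ on $\scrY$, invariant under $K$ and $\mathsf E_m$, such that $w'=(1-\chi)w_{F'}$ satisfies
\[
|w'|\leq\delta,\qquad\|w'\|_2\ll1,\qquad[w']\ll_\delta1
\]
at finite $T$. Put $F''=F'-\widehat{\chi w_{F'}}$, which equals $(F'-\widehat{w_{F'}})+\widehat{w'}$. By Lemma \ref{lemSparse}, as $r\to\infty$,
\begin{equation}\label{split}
\scrR_rF''=F_1+F_2,\qquad\|F_1\|_2=o(q^{1/2}),\qquad\|F_2\|_4\ll q^{1/4}(\delta^{1/2}+o(1)).
\end{equation}
A decomposition with these bounds persists in the limit $T\to\infty$.

Split $\psi$ into $O(1/q)$ pieces $\psi_j$, on each of which the $2$-adic component of $x$ lies in a ball of radius $\asymp2^{-r}$ with centre $x_j$. For a suitable implied constant, $S_j=\sum a_z\psi_j(z)$ is invariant under the conjugate of $\scrR_r$ by the translation $x_j$. The estimate \eqref{split} also holds for these conjugates, since $F''$ has only finitely many such translates. Now $\|S_j\|_1\ll q$ and $\|S_j\|_2\ll q^{1/2}$, so $\|S_j\|_{4/3}\ll q^{3/4}$. H\"older's inequality gives $|\EE S_jF''|\ll q(\delta^{1/2}+o(1))$. Summing over $j$, we get $\EE\sum a_z\psi(z)F''=O(\delta^{1/2})$.

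On the other hand, Lemma \ref{lemPairs} gives
\[
\EE\sum a_z\psi(z)\,\widehat{\chi w_{F'}}=\EE\sum a_z\psi(z)(\chi w_{F'})(z^*).
\]
Letting $\delta\to0$ completes the proof.
\end{proof}

In particular, given the position of $z\in\Omega$, the configuration $\Omega$ is independent of the marks of $z$. We need a weaker statement for two points.

\begin{lem}\label{lemTwo}
Let $\Theta=\psi(z,z')\prod_{z''\in\Omega\setminus\{z,z'\}}(1-\phi(z''))$, where $\psi$ and $\phi$ are bounded, measurable and compactly supported, and $0\leq\phi<\frac12$. For marks $a,a'$ on $\Omega$,
\begin{equation}
\EE\sum_{z\neq z'}a_za'_{z'}\Theta=\EE\sum_{z\neq z'}\bar a(z)\bar a'(z')\Theta .
\end{equation}
\end{lem}

\begin{proof}
By approximation we may assume that $\psi$ and $\phi$ are smooth. We may also assume that, on the support of $\psi$, $\xi\neq\pm\xi'$ and the $2$-adic components of $x,x'$ lie in disjoint balls. Let $M=4^r$, and let $\Theta_r$ be $M^2$ times the average of $\Theta$ over those $u(B,c)$ with entries in $2^{-r}\ZZ_2$. Then $\Theta_r$ is bounded, and it is supported on $z,z'\in W$ for a set $W$ of volume $O(M)$. In both sums we may replace $\Theta$ by $M^{-2}\Theta_r$.

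At finite $T$, put $\kappa(z,z')=\EE_{z,z'}\Theta_r$. The average includes the group $\{u(B,-xB):(x-x')B=0\}$, which fixes both points and has large linear part. By Lemma \ref{lemMix},
\begin{equation}\label{twoerg}
\EE_{z,z'}|\Theta_r-\kappa|\to0\qquad(r\to\infty),
\end{equation}
uniformly in $T,z,z'$.

We claim that, for fixed $r$, the kernels $\kappa$ are precompact in the cut norm
\[
\|\kappa\|_\square=\sup_{|f|,|f'|\leq1}\Big|\iint\kappa(z,z')f(z)f'(z')\,dz\,dz'\Big|.
\]
They depend on the pair of labels only through its $K$-orbit, and countably many orbits carry full measure. They are equicontinuous in $L^1$ under small shifts of $t$ and $t'$. Indeed, $v$ and $v'$ are independent, so such shifts are induced by maps $\exp(X/T)$ with $X$ small. It is therefore enough to treat bounded kernels on $\S\times\S$ that are equicontinuous in $L^2$ under simultaneous rotations.

Let $\mathsf K$ be the associated operator, and let $f$ be a unit vector orthogonal to all harmonics of degree less than $l$. Schur orthogonality gives
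\[
\int_{\SO(n)}\|\mathsf K(gf)\|^2\,dg\leq\|\mathsf K\|_{\mathrm{HS}}^2/\dim\scrH_l .
\]
But $\|\mathsf K(gf)\|\geq\|\mathsf Kf\|-\ve$ for $g$ in a neighbourhood of the identity that depends only on $\ve$. So $\|\mathsf Kf\|\to0$ uniformly as $l\to\infty$. The same holds for the adjoint, and the claim follows.

Choose a continuous kernel $\kappa_0$, independent of $T$ and with the same bound, such that $h=\kappa-\kappa_0$ has $\lim\|h\|_\square\leq M$. Let $N=\#(\Lambda\cap W)$. For all weights $|a|,|a'|\leq1$, two applications of Cauchy--Schwarz give
\[
\Big|\sum a_za'_{z'}h(z,z')\Big|^4\leq N^4\sum_{z_1,\ldots,z_4}h(z_1,z_2)h(z_3,z_2)h(z_3,z_4)h(z_1,z_4).
\]
By \eqref{Siegel} and \eqref{dependent}, the last sum has expectation $O(M^2\|h\|_\square+M^3)=O(M^3)$. Together with \eqref{twoerg}, this yields
\[
M^{-2}\,\EE\sup_{|a|,|a'|\leq1}\Big|\sum a_za'_{z'}(\Theta_r-\kappa_0)\Big|\to0\qquad(r\to\infty),
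\]
and the estimate passes to the limit process. With $\kappa_0$ in place of $\Theta_r$, the two sums in the statement agree by Lemma \ref{lemPairs}.
\end{proof}

\section{Prediction}\label{secPredict}

From now on we restrict $\scrY$ and $\Omega$ to $x\in\hZ^{n-2}$. Until the end of Section \ref{secProp} we make the following assumption, which will lead to a contradiction:
\begin{equation}\label{assume}
\text{the restriction of $\Omega$ to some finite set of shells is not Poisson.}
\end{equation}

For a finite set $\scrT$ of shells, let $\scrY_\scrT$ be their union. By a \emph{quotient} $\pi:\scrY_\scrT\to\scrZ$ we mean a surjection onto a finite disjoint union of spaces
\[
\S\times\hZ^{n-2}\times\RR\times(\Ad_f^2/\scrK_i),\qquad\scrK_i\text{ a compact open subgroup},
\]
which on each shell is a constant translation of $(t,y)$ followed by the natural projection to one component. Shells mapped to the same component must have the same $\rho$. We regard functions on $\scrZ$ as functions on $\scrY$.

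\begin{prop}\label{propPredict}
There is a quotient $\pi:\scrY_\scrT\to\scrZ$ with the following properties, in which $\psi$ ranges over the test functions on $\scrZ$.
\begin{enumerate}
\item[(a)] For every $z\in\scrY_\scrT$, some $W_\psi(z)$ is nonzero.
\item[(b)] Let $z\in\scrY_\scrT$ and $z'\in\scrY$ be parallel. Then $W_\psi(z)=W_\psi(z')$ for all $\psi$ if and only if $z'\in\scrY_\scrT$ and $\pi z=\pi z'$.
\item[(c)] Given $\Pi=\pi(\Omega\cap\scrY_\scrT)$, the shells of its points are chosen independently, with probabilities proportional to their measure in the fibre.
\end{enumerate}
\end{prop}

\begin{proof}
Take a minimal set of shells as in \eqref{assume}. On it, $\Psi(\phi)=\log\EE F_\phi+\int\phi$ is not identically zero, but $\Psi(\phi)=0$ whenever $\phi$ vanishes on one of the shells. Fix $\phi$ with $\Psi(\phi)\neq0$. Multiply it on each shell by a factor $s_\sigma\in[0,1]$, choosing the factors to maximise $\Psi^2-\ve\sum s_\sigma$. For small $\ve$, all $s_\sigma$ are positive and all $\partial\Psi/\partial s_\sigma$ are nonzero. By \eqref{Wprop}, the new $\phi$ has $W_\phi\not\equiv0$ on each of these shells.

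Hence, for suitable $\delta_0,C_0>0$, there is a nonempty set $\scrT$ with the following property: some test function $\phi$ on $\scrY_\scrT$ has $\|\phi\|_2\leq C_0$ and $\|W_\phi\|_{L^2(\sigma)}\geq\delta_0$ for all $\sigma\in\scrT$. The size of such a set is bounded, by \eqref{Wprop}. Choose $\scrT$ maximal, together with its $\phi$.

Let $\scrZ_0=\scrY_\scrT/\scrK$, where $\scrK$ is a compact open group of $y$-periods of $\phi$. Given $\scrZ_i$, call two parallel points of $\scrY_\scrT$ equivalent if $W_\psi$ takes the same value at them for all test functions $\psi$ on $\scrZ_i$. Let $\scrZ_{i+1}$ be the set of classes. The relation is invariant under $A$ and $\scrC$. It therefore defines a quotient in our sense, provided its group of periods in $(t,y)$ is compact on each shell. Inductively, each $\scrZ_{i+1}$ is a factor of $\scrZ_i$.

For $\psi$ on $\scrZ_i$, let $\bar\psi$ be its average over the fibres of $\scrZ_{i+1}$. Along the segment from $\psi$ to $\bar\psi$ the derivative in \eqref{Wprop} vanishes, since all the functions $W$ involved are constant on these fibres. Thus
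\begin{equation}\label{avg}
\EE F_\psi=\EE F_{\bar\psi}.
\end{equation}
Differentiating \eqref{avg} in directions defined on $\scrZ_{i+1}$ shows that $W_\psi=W_{\bar\psi}$ on $\scrY_\scrT$. Consequently the successive averages of $\phi$ all have the same $W$ on $\scrY_\scrT$. This function is nonzero on each shell and tends to zero at infinity. All period groups are therefore contained in one compact group, and the sequence $\scrZ_i$ stabilises. Let $\scrZ$ be its final term.

Property (a) holds since $A$ and $\scrC$ together act transitively on each shell. Property (c) is the iterate of \eqref{avg}. Property (b) holds by construction when $z'\in\scrY_\scrT$. Suppose that $z'$ lies on a shell $\sigma\notin\scrT$ and has the same values $W_\psi$ as $z$. Let $\bar\phi$ be the final average of $\phi$. By invariance, $W_{\bar\phi}$ on $\sigma$ is a translate of $W_{\bar\phi}$ on the shell of $z$. Since $\|\bar\phi\|_2\leq C_0$, we could add $\sigma$ to $\scrT$, contrary to maximality.
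\end{proof}

\section{Joinings near the diagonal}\label{secRigid}

Let $\nu$ be the law of $\Pi$. We write points of $\scrZ$ as $(b,t,y)$. Here $b$ consists of the component, $\xi$ and $x$, and ranges over a compact space $\scrB$. For $f\in L^\infty(\scrB)$, let $\Pi+f$ be the image of $\Pi$ under $t\mapsto t+f(b)$. Let $\scrD$ be the closed group of those $f$ that preserve $\nu$, and let $V$ be its largest linear subspace. Then $V$ contains the shears \eqref{shear} and is invariant under $\scrC$.

Two points are \emph{partners} if they have the same $b$ and $y$. They are \emph{$\ve$-partners} if in addition $|t-t'|\leq\ve$.

\begin{prop}\label{propRigid}
The space $V$ is finite-dimensional. Moreover, for every $\ve_1>0$ there is $\ve_0>0$ with the following property. Let $(\Pi,\Pi')$ be an ergodic $A$-invariant coupling of $\nu$ with itself. If the points of $\Pi$ without an $\ve_0$-partner in $\Pi'$ have intensity at most $\ve_0$, then $\Pi'=\Pi+f$ for some $f\in V$ with $\|f\|_\infty\leq\ve_1$.
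\end{prop}

\begin{proof}
By Proposition \ref{propPredict}(a), each fibre over $\scrB$ carries a nonzero function $W_\psi$, and it decays in $t$. By compactness there are $c>0$ and finitely many $\psi$ such that, for each $b$, one of them satisfies
\begin{equation}\label{immersion}
|\partial_tW_\psi(b,t,0)|\geq c\qquad\text{for }|t|\leq c .
\end{equation}

\emph{Symmetries.} For $f\in\scrD$ we have $W_\psi(z+f)=\EE_zF^!_{\psi(\cdot+f)}-\EE F_\psi$. Expand both sides to first order in $f$. By \eqref{immersion},
\[
f=\mathsf Kf+O(\|f\|_\infty^2),
\]
where $\mathsf K$ is an integral operator on $\scrB$. Its kernel is bounded, because $\Pi$ has constant pair correlation density. So $\mathsf K^2$ is compact on $L^\infty$. Since $V\subset\ker(1-\mathsf K)$, the space $V$ is finite-dimensional.

We claim that $V$ is open in $\scrD$. Otherwise there are nonzero $f_j\to0$ in $\scrD$ whose distance from $V$ equals $\|f_j\|_\infty$. By compactness of $\mathsf K^2$, a subsequence of $f_j/\|f_j\|_\infty$ converges. Its limit spans a line in $\scrD$ that is not in $V$, which is impossible.

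\emph{Every point has a partner.} We may assume that $\ve_1$ is small. Extend the coupling to an ergodic coupling $(\Omega,\Omega')$. Let $z'\in\Omega'\cap\scrY_\scrT$, and form the products $F^!_\psi(\Omega)$ and $F^!_\psi(\Omega')$, omitting any point parallel to $z'$. Their difference is bounded by a sum over the other points near the support of $\psi$. In this sum a pair of $\ve_0$-partners contributes $O(\ve_0)$ and an unmatched point contributes $O(1)$. Unmatched points have the same intensity in both processes. Lemma \ref{lemPairs} thus gives $\langle|F^!_\psi(\Omega)-F^!_\psi(\Omega')|\rangle_{z'}\ll_\psi\ve_0$. By Lemma \ref{lemOne},
\begin{equation}\label{close}
|W_\psi(z'^*)-W_\psi(z')|\ll_\psi\ve_0 .
\end{equation}

By invariance it is enough to consider $z'$ in a compact set. We use Proposition \ref{propPredict}(a),(b), together with the continuity and decay of the $W_\psi$. They show that, for small $\ve_0$, finitely many of the inequalities \eqref{close} force $z'^*$ to exist, to lie in $\scrY_\scrT$, and to project to an $\ve_1$-partner of $\pi z'$. By symmetry, $\Pi'$ is obtained from $\Pi$ by shifting each point by an amount $D_z$ in the variable $t$, with $|D_z|\leq\ve_1$.

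\emph{The shift depends only on $b$.} Let $\bar D(b)$ be the mean of the mark $D$ over the base point $b$. Put $\Delta=D-\bar D$ and $s=\|\Delta\|_\infty\leq2\ve_1$. Write $\psi_1=\psi(\cdot+\bar D)$. For $z\in\Pi$, Taylor's formula gives
\[
F^!_\psi(\Pi')=F^!_{\psi_1}(\Pi)+\sum_{z'\neq z}\Delta_{z'}\Theta(z,z')+O(s^2N^2),
\]
where $\Theta(z,z')=-\partial_t\psi_1(z')\prod_{z''\neq z,z'}(1-\psi_1(z''))$ and $N$ counts the points in a fixed compact set.

Apply $\langle\,\cdot\,\rangle_z$. The linear term disappears, by Lemma \ref{lemTwo} and Proposition \ref{propPredict}(c), since $\Delta$ has mean zero. By Lemma \ref{lemOne} we are left with
\[
W_\psi(z+D_z)=\EE_zF^!_{\psi_1}-\EE F_\psi+O(s^2).
\]
The main term on the right depends only on the position of $z$ in $\scrZ$, again by (c). By \eqref{immersion}, for given $b$ the shift $D_z$ lies in an interval of length $O(s^2)$. Hence $s\ll s^2$, and so $s=0$ if $\ve_1$ is small. Thus $\Pi'=\Pi+\bar D$ and $\bar D\in\scrD$. As $V$ is open in $\scrD$, we have $\bar D\in V$.
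\end{proof}

\section{Propagation to large scales}\label{secProp}

Since $V$ is finite-dimensional and $\scrC$-invariant, its elements are polynomials in $\xi$ that depend on $x$ only modulo some integer $m$. Thus we may view them as functions on a finite union of spheres. On each sphere, $V$ restricts to a finite sum of spaces $\scrH_l$ that includes $\scrH_1$ and $\scrH_2$. Let $\BB_R$ be the ball of radius $R$ for a Euclidean norm on $V$.

\subsection{Curvature}
The following lemma fails for a flat hypersurface, as it must in view of \cite{Kallenberg}.

\begin{lem}\label{lemCurv}
{\rm(i)} Let $\zeta:\BB_1\to V$ be bounded and measurable. Suppose that, for almost every $b$, the function $f\mapsto\zeta(f)(b)$ has the form $\delta_2+df_b(\delta_1)$, where the tangent vector $\delta_1$ and the number $\delta_2$ depend on $f$ only through $f(b)$. Then
\[
\zeta(f)=\zeta_0+\gamma f+Xf,
\]
where $\zeta_0\in V$, $\gamma$ is a function, $X$ is a vector field, and the operator $\gamma+X$ preserves $V$.

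{\rm(ii)} On each sphere, the operators $\gamma+X$ that preserve the restriction of $V$ form a Lie algebra of dimension less than $n(n-1)$.
\end{lem}

\begin{proof}
Polynomial functions on the sphere are filtered by degree. The associated graded ring is $\RR[\xi]/(|\xi|^2)$, which is a domain.

(i) The hypothesis gives two linear differential equations. First, $\partial_a\partial_{a'}\zeta(\cdot)(b)=0$ whenever $a,a'\in V$ vanish at $b$. Second, $\partial_a\zeta(\cdot)(b)=0$ whenever $a$ vanishes to second order at $b$. After mollifying $\zeta$, both hold for every $b$. The Hessian $S:V\times V\to V$ of $\zeta$ at any point therefore satisfies
\[
S(a,a')=a\,p(a')+a'\,p(a),
\]
where $a\mapsto p(a)(b)$ is a linear form in the $1$-jet of $a$ at $b$.

Work on one sphere. Since $\sum\xi_i^2=1$, we have $p(a)=\sum_i\big(\xi_iS(\xi_i,a)-\frac12S(\xi_i,\xi_i)a\big)$, so $p(a)$ is a polynomial. If $a$ has maximal degree, then $2a\,p(a)=S(a,a)\in V$ forces $p(a)$ to be constant. Such $a$ span $V$, so $p(a)$ is constant for all $a$. On linear functions, $p$ is evaluation at a fixed vector $e$. This determines $p$ on all $1$-jets, and for a traceless quadratic form $Q$ it gives
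\[
p(Q)=2Q(\xi,e)-(e\cdot\xi)Q(\xi,\xi).
\]
The right side is both odd and constant, so it vanishes for all $Q$. Hence $e=0$ and $S=0$. Thus $\zeta$ is affine. By the second equation, its linear part is a first order operator.

(ii) Applying $\gamma+X$ to the functions $\xi_i$ shows that $\gamma$ and $X\xi_i$ are polynomials. Let $j=\max(\deg\gamma,\max_i\deg X\xi_i-1)$, and let $\gamma_j+X_j$ be the leading part, acting on the graded ring. Let $d\geq2$ be the top degree in $V$.

If $j\geq1$, the leading part annihilates $a^d$ for every linear form $a$, so $X_ja=-\gamma_ja/d$. It then acts in degree $l$ as multiplication by $(1-l/d)\gamma_j$. So whenever a degree $l<d$ occurs in $V$, the degree $l+j$ occurs as well. Starting from $l=1$ and $l=2$, we get $d\equiv1\equiv2\pmod j$, so $j=1$. The leading parts with $j=1$ span at most $n$ dimensions. For $j=0$, the function $\gamma_0$ is constant and $X_0$ is a linear field tangent to the cone $|\xi|^2=0$. This gives at most $\binom n2+2$ dimensions. No nonzero constant field is tangent to the cone, so $j=-1$ does not occur. Finally, $\binom n2+n+2<n(n-1)$ for $n\geq5$.
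\end{proof}

\subsection{Corrections}
Let $\scrN$ be the Lie group generated by the shears in $V$ and by the flows of the fields $X-\gamma t\partial_t$, where $\gamma+X$ preserves $V$. It normalises the shears. We say that an element has \emph{size} $(\eta,s)$ if it is the product of a shear of norm at most $s$ and an element of the subgroup generated by these flows that lies within distance $\eta$ of the identity.

For large $r$, put $N=r!$. Let $U_r$ consist of those $u(B,c)$ with entries in $N^{-1}\hZ$, and let $\scrZ_r$ be the part of $\scrZ$ where $y\in N^{-1}\hZ^2$. The \emph{class} of a point of $\scrZ_r$ consists of its component and the residues of $x$ and $Ny$ modulo $m$. A class is \emph{seen from} $u(B,c)\in U_r$ if $N(y+xB+c)\equiv0\pmod m$ on it. A \emph{correction} is a map of $\scrZ_r$ that fixes $x$ and $y$ and, for each $u\in U_r$, acts as a single element of $\scrN$ on the classes seen from $u$. Corrections form a group. We extend them by the identity outside $\scrZ_r$, and measure their size by the maximum over $u$.

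Fix a metric $\varrho\leq1$ for the vague topology on configurations. Let $d_R(\omega,\omega')$ be the average of $\varrho((\omega+f)u,(\omega'+f)u)$ over $(f,u)\in\BB_R\times U_r$.

For each $r$ there is a set $\scrG_r$ of configurations, of positive $\nu$-measure, on which the following hold uniformly as $R\to\infty$.
\begin{enumerate}
\item[(G1)] The averages over $\BB_R\times U_r$ of each function in a fixed countable list converge, and the limits tend to the $\nu$-means as $r\to\infty$. The list consists of a convergence-determining family of bounded continuous functions, and the cubes of the numbers of points in an exhausting sequence of compact sets.
\item[(G2)] The measures $R^{-1}\sum_{z\in\omega\cap\scrZ_r}\delta_{(b,t/R,y)}$ converge to the intensity measure.
\item[(G3)] For large $R$, distinct points of $\omega\cap\scrZ_r$ with $|t|\leq R$ have $|\xi-\xi'|\geq R^{-0.9}$.
\end{enumerate}
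Here (G1) follows from the ergodic theorems for $V$ and $U$. Properties (G2) and (G3) follow from the pair correlation and the Borel--Cantelli lemma. Uniformity comes from Egorov's theorem.

Fix one class, and fix $n$ small caps in $\S$ such that any $n$ points chosen one near each cap are affinely independent. Say that $\omega$ and $\omega'$ are \emph{matched at scale $R$} if, for each cap, at least $c_rR$ points $z$ of $\omega$ have the following properties. They belong to the fixed class, their direction lies in the cap, $|t|\leq R$, and $\omega'$ has a point of the same class with $|\xi'-\xi|\leq1/R$ and $|t'-t|\leq1$. Here $c_r>0$ is a sufficiently small constant.

\begin{prop}\label{propStep}
There are $\ve,\eta,C,R_0>0$ and $r$ such that the following holds for all $R\geq R_0$. Let $\omega,\omega'\in\scrG_r$, and let $g$ be a correction of size $(\eta,\sqrt R)$ with $d_R(\omega,g\omega')\leq\ve$. Then there is a correction $h$ of size $(C/R,C)$ such that $d_R(\omega,hg\omega')\leq\ve/2$, and $\omega$ and $hg\omega'$ are matched at scale $R$.
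\end{prop}

\begin{proof}
Fix $\ve$ small and $C$ large. If the statement fails, then for each $r$ there is a sequence of counterexamples with $R\to\infty$ and $\eta\to0$. We take limits along subsequences, first in $R$ and then in $r$.

\emph{Step 1: the local limit.} Choose $(f,u(B,c))$ uniformly in $\BB_1\times U_r$, and call $(f,NB,Nc)$ the \emph{location}. It is uniform in a compact space that does not depend on $r$. Jointly with the location, the pair $((\omega+Rf)u,(g\omega'+Rf)u)$ converges in distribution to a pair $(\Pi,\Pi')$. Given the location, this pair is $A$-invariant.

By (G1), both marginals are $\nu$, and second moments of point counts converge. The correction does not affect this. Indeed, its size is $(o(1),o(R))$, so it changes the averaging ball by a vanishing proportion and the local configuration by $o(1)$. We decompose the limit into ergodic components.

A point $(b,t,y)$ of $\omega$ is moved close to $t=0$, $y=0$ when the location is close to the \emph{flat}
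\[
H(b,\tau,\tilde y)=\{(f,\tilde B,\tilde c):f(b)=-\tau,\ x\tilde B+\tilde c=-\tilde y\},\qquad\tau=t/R,\quad\tilde y=Ny .
\]
We use the following fact:
\begin{equation}\label{ac}
\text{the integral over $b$ of the Haar measures on the $H(b,0,0)$ is absolutely continuous.}
\end{equation}
For the real factor, this holds because $(\xi,f)\mapsto f$ is a submersion of $\{f(\xi)=0\}$ wherever $df_\xi\neq0$. For the adelic factor, it holds because $x\mapsto x\tilde B$ has open image for almost every $\tilde B$, since $n-2\geq3$. Let $\scrI$ be the operator that takes a function of flats to its integral over the flats through a given location. By \eqref{ac}, $\scrI\scrI^*$ is a convolution with an integrable kernel, restricted to a compact set. Hence $\scrI$ is compact on $L^2$.

\emph{Step 2: offsets.} Let $z\in\omega\cap\scrZ_r$ with $t=O(R)$. By (G3), there is at most one point $z'\in g\omega'\cap\scrZ_r$ in the same component with $t'=O(R)$ and $|\xi'-\xi|\leq R^{-0.95}$. We call it the \emph{candidate} of $z$.

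All pairs of partners in the limit arise from candidates. To see this, let $\psi$ be the hundredth derivative of a function in $C_c^\infty(\RR)$. Consider a pair with $|\xi'-\xi|>R^{-0.95}$, and integrate $\psi(t+Rf(b))\psi(t'+Rf(b'))$ against a smooth weight in $f$. Integration by parts along a direction $a$ with $a(b')=0$ and $|a(b)|\gg|\xi'-\xi|$ shows that the result is $O(R^{-5})$. The sum over the $O_r(R^2)$ such pairs therefore tends to zero. In the limit, non-parallel pairs contribute nothing, because $\int\psi=0$ and $P$ translates $t,t'$ independently. So the finite measure that records $t'-t$ for partners not arising from candidates annihilates all the autocorrelations of such $\psi$. It is therefore zero.

Call a candidate \emph{aligned} if $zu$ and $z'u$ have the same $y$ for every $u\in U_r$. Aligned points have the same class, and $x'-x\to0$ as $r\to\infty$. Define the \emph{offset} of $z$ to be
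\[
\delta=(\delta_1,\delta_2)=(R(\xi'-\xi),\,t'-t)
\]
if it has an aligned candidate, and $\delta=\infty$ otherwise. Offsets take values in a one-point compactification. In the limit, a point with finite offset has a partner at every location on its flat, with displacement
\begin{equation}\label{displ}
D_\delta(f)=\delta_2+df_b(\delta_1).
\end{equation}
A point with infinite offset has a partner at no more than half of these locations. Indeed, for a non-aligned candidate the two labels agree only for $B$ in a coset of a proper subgroup. For an aligned candidate with $\delta\to\infty$, the displacement tends to infinity in measure on the flat.

\emph{Step 3: offsets do not fluctuate.} By (G2), the joint empirical distribution of flats and offsets converges. Let $\mathsf p_H$ be the limiting conditional law of the offset, given the flat $H$. We claim that, in almost every ergodic component, the points over $b$ have offset distribution $\mathsf p_H$, where $H$ is the flat over $b$ through the location.

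For a continuous function $\varphi(b,\delta)$, let $\bar\varphi$ be the intensity of $\varphi$ in the ergodic component. Let $I_\varphi$ be the predicted value, that is, $\scrI$ applied to $H\mapsto\int\varphi\,d\mathsf p_H$. Fubini's theorem gives $\EE(\bar\varphi\mid\text{location})=I_\varphi$. Now let $\varphi_1,\varphi_2$ be supported over disjoint caps, so that the corresponding hyperplanes in $V$ are uniformly transversal. For fixed $r$ and $u$, the coarea formula shows that, as $R\to\infty$, the mean product of the two local sums tends to the mean product of the two predicted values. This identity survives $r\to\infty$, because $\scrI$ is compact and so turns weak convergence into strong convergence. By Lemma \ref{lemPairs}, we obtain $\EE\bar\varphi_1\bar\varphi_2=\EE I_{\varphi_1}I_{\varphi_2}$. All the intensities involved have bounded density. Subdividing into small caps therefore gives $\EE\bar\varphi^2=\EE I_\varphi^2$, and so $\bar\varphi=I_\varphi$.

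\emph{Step 4: every component is a graph.} Let $\ve_0$ be given by Proposition \ref{propRigid} for the bound $1$, and let $\ve_1$ be much smaller than $\ve_0$. We have $\EE\varrho(\Pi,\Pi')\leq\ve$. In most components, therefore, most points of $\Pi$ have a nearby point of $\Pi'$. By Lemma \ref{lemPairs}, that point is usually a partner. Let $\mathcal E$ be the event that the component is the graph of a shear in $V$ of norm at most $\ve_1$. By Proposition \ref{propRigid}, the probability of $\mathcal E$ tends to one as $\ve\to0$.

Call a flat \emph{rich} if the conditional probability of $\mathcal E$, given the location, has average greater than $\frac12$ over the locations on the flat. By Step 3, points on a rich flat have an $\ve_1$-partner at more than half of these locations. By Step 2, their offsets are finite. The affine function \eqref{displ} is bounded by $\ve_1$ on half of a Euclidean ball, so it is $O(\ve_1)$ on the whole ball.

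Now take any location. All but a small proportion of the flats through it meet $\BB_1$ in a set whose measure is bounded below. By \eqref{ac}, the average over these flats of the conditional probability of the complement of $\mathcal E$ tends to zero with $\ve$, uniformly in the location. So for small $\ve$, all but a small proportion of the flats through any location are rich. By Step 3, almost every component then satisfies the hypothesis of Proposition \ref{propRigid}. Hence almost surely $\Pi'=\Pi+\zeta$, with $\zeta\in V$ and $\|\zeta\|_\infty\leq1$.

\emph{Step 5: the correction.} Repeating the argument with this almost sure event shows that almost all offsets are finite, and that $\zeta(b)=D_\delta(f)$. By Step 3, $\zeta$ is a function of the location. Since $D_\delta$ determines $\delta$, the offset is a function of the flat. For almost every $(\tilde B,\tilde c)$, Lemma \ref{lemCurv}(i) now gives $\zeta=\zeta_0+\gamma f+Xf$, with bounded coefficients. Hence
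\begin{equation}\label{offset}
\delta=\big(X(b),\ \zeta_0(b)-\gamma(b)\tau\big).
\end{equation}

The coefficients at $b$ are unchanged when $(\tilde B,\tilde c)$ moves along the subgroup $x\tilde B+\tilde c=0$, since this does not change the flat. They also depend on $x$ only modulo $m$. The subgroups with $x\equiv x_0\pmod m$ generate the group $x_0\tilde B+\tilde c\equiv0\pmod m$. So the coefficients in \eqref{offset} depend only on $\xi$ and the class.

The shear $-\zeta_0$, followed by the flow of $X-\gamma t\partial_t$ for time $-1/R$, thus defines a correction $h$ of size $(C/R,C)$. After applying $h$, the offsets tend to zero in probability and the limiting coupling is the diagonal. So the conclusion holds for large $r$ and late terms of the sequence. This contradiction proves the proposition.
\end{proof}

\subsection{The contradiction}\label{secContra}
Take the constants of Proposition \ref{propStep}. Choose $\vartheta>0$ so small that $d_{(1+\vartheta)R}\leq d_R+\ve/2$, and put $R_j=(1+\vartheta)^jR_0$. Enlarge $R_0$ so that $\sum_jC/R_j$ is much smaller than $\eta$ and $j+1$ is always much smaller than $\sqrt{R_j}$.

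The pseudometric $d_{R_0}$ is continuous on a separable space. Hence $\scrG_r$ contains a set $\scrG'$ of positive measure and of $d_{R_0}$-diameter at most $\ve$. Let $\omega,\omega'\in\scrG'$. By induction, for every $R=R_j$ there is a correction $g$ of size $(\eta,O(\log R))$ such that $\omega$ and $g\omega'$ are matched at scale $R$.

Fix $\omega\in\scrG'$, and let $\omega'$ have law $\nu$. On the fixed class, $g$ is a shear of size $O(\log R)$ times a bounded element $g_0$ of a Lie group. By Lemma \ref{lemCurv}(ii), this group has dimension $D<n(n-1)$. We may take $g_0$ from a net of $O(R^D)$ elements, at the cost of errors $O(1/R)$ in $\xi$ and $O(1)$ in $t$.

Fix such a $g_0$, and consider $n$-tuples of points of $\omega$ in the fixed class with $|t|\leq R$, one in each cap. There are $O(R^n)$ of them. For a point to be matched, $\omega'$ must meet a prescribed set of measure $O(R^{1-n}\log R)$. The $n$ sets belonging to one tuple lie over affinely independent directions, on shells with the same $\rho$. So by \eqref{Siegel}, the expected number of matched tuples is $O(R^n(R^{1-n}\log R)^n)$. A matching requires at least $(c_rR)^n$ such tuples. Markov's inequality and a union bound over the net give
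\[
\nu(\scrG')\ll R^{D-n(n-1)}(\log R)^n .
\]
The right side tends to zero as $j\to\infty$, but $\nu(\scrG')>0$. Therefore \eqref{assume} is false.

\section{Poisson and extreme value laws}\label{secX}

\begin{proof}[Proof of Theorem \ref{mainthm}]
Given sequences $T_1,\ldots,T_j$ as in the statement, take $T=T_1$ and include these sequences in $\mathfrak S$. They are distinct shells. We have shown that $\Omega$ is Poisson on them, for every choice of ultrafilter. Restricting to labels in $\hZ^n$ proves the theorem for $\lambda=\mu$.

For general $\lambda$, we may assume by approximation that its density is continuous and compactly supported. This density is asymptotically invariant under the affine maps that induce a fixed ball in $P$. When computing $\lim\int F_\phi\,d\lambda$, we may therefore replace $F_\phi$ by its average over that ball. The limiting Poisson process is ergodic under $P$. So for a large ball, the average is close in $L^2(\mu)$ to the constant $\EE F_\phi$. The Laplace functionals thus have the same limits for $\lambda$ as for $\mu$.
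\end{proof}

\begin{proof}[Proof of Corollary \ref{corGumbel}]
The event occurs if and only if $\scrL$ has a point with $\big||v|-R\big|<e^{-Y}R^{1-n}$. With $T=\omega_nR^n$, this is the condition that $E(v)-T$ lies in an interval whose endpoints tend to $\pm n\omega_ne^{-Y}$. Now apply Theorem \ref{mainthm}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmBT}]
First let $h$ have compact support. Let $\Psi(\Xi)$ be the sum, over the points of $\Xi$ with $t\in[0,1]$, of $h$ evaluated at the next $j$ gaps in $t$. This functional is almost surely continuous for the Poisson process. Its Poisson mean is the integral $I$ in the statement. By \eqref{Siegel} and \eqref{dependent}, $\Psi(\Xi_s)$ has uniformly bounded fourth moments.

For fixed distinct $\tau,\tau'\in(0,1)$, Theorem \ref{mainthm} gives $\EE\Psi(\Xi_{\tau T})\to I$ and $\EE\Psi(\Xi_{\tau T})\Psi(\Xi_{\tau'T})\to I^2$. By dominated convergence,
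\[
\frac1T\int_0^T\Psi(\Xi_s)\,ds\to I\qquad\text{in }L^2(\mu).
\]
Since $E_N\sim N$ for every $\scrL$, this proves the theorem for compactly supported $h$. The limit is a probability measure, so the result extends to all bounded continuous $h$.
\end{proof}

\end{document}
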